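\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\textup{\theenumi}}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\operatorname{K}}
\newcommand{\KK}{\operatorname{KK}}
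\newcommand{\Es}{\operatorname{Ext_s}}
\newcommand{\Ew}{\operatorname{Ext_w}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HS}{\operatorname{HS}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}

\title{Extension groups of $C^*$-algebras\\ without the local lifting property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a separable unital simple $C^*$-algebra which fails the local
lifting property, although every unital essential extension of it by the compact
operators splits. Hence the local lifting property is not necessary for the
Brown--Douglas--Fillmore semigroup $\operatorname{Ext}$ to be a group. This
answers in the negative a question left open by Kirchberg's work on non-semisplit
extensions. More generally, the strong and weak extension groups of any separable
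unital nuclear $C^*$-algebra, for instance of a Cuntz--Krieger algebra, are
realized by a simple $C^*$-algebra which fails the local lifting property and all
of whose extensions are invertible.
\end{abstract}

\section{Introduction}

Let $\A$ be a separable unital $C^*$-algebra and $H$ a separable infinite
dimensional Hilbert space. We write $\calK(H)$ for the compact operators and
$\pi:\B(H)\to\Q(H)$ for the quotient map onto the Calkin algebra. A unital
essential extension
\begin{equation}\label{eq:ext}
0\longrightarrow\calK(H)\longrightarrow\mathcal{E}\longrightarrow\A\longrightarrow 0
\end{equation}
is described by its Busby invariant, a unital $*$-monomorphism
$\tau:\A\to\Q(H)$. The strong and the weak equivalence classes of extensions form
abelian semigroups $\Es(\A)$ and $\Ew(\A)$. When these semigroups are groups, they
are K-homology groups and can be computed (see \cite{HR}). For example,
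Matsumoto's K-theoretic duality \cite{Ma} identifies the strong extension group of
a Cuntz--Krieger algebra $\calO_A$ with the $\K_0$-group of the Toeplitz algebra
$\T_{A^t}$. That duality, like most of extension theory, is formulated for nuclear
$C^*$-algebras, where all extensions are known to be invertible. In this paper we
ask which property of $\A$ is responsible for invertibility.

Brown--Douglas--Fillmore \cite{BDF} proved that $\Es(\A)$ is a group for
commutative $\A$. Arveson \cite{Arveson} showed that the class of $\tau$ is
invertible exactly when $\tau$ has a completely positive lift, so that the
theorem of Choi--Effros \cite{CE} settles the nuclear case. Non-invertible
extensions were found by Anderson \cite{Anderson}, by Wassermann \cite{Wa} from
groups with property (T), and by Haagerup--Thorbj{\o}rnsen \cite{HT} for reduced
free group $C^*$-algebras. Kirchberg \cite{Ki} introduced the local lifting
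property (LLP). He showed that the LLP makes $\Es(\A)$ a group, and that $\A$ has
the LLP if and only if the extension semigroup of the \emph{cone} over $\A$ is a
group. This left the following question (cf.\ \cite{Oz}, \cite{BO}, \cite{ISW}).
\begin{center}
\emph{If $\Es(\A)$ is a group, must $\A$ have the LLP?}
\end{center}
We show that the answer is no, even when the group is trivial.

\begin{theorem}\label{thm:main1}
There exists a separable unital simple purely infinite $C^*$-algebra $\A$ without
the LLP such that every unital $*$-homomorphism $\A\to\Q(H)$ lifts to a unital
$*$-homomorphism $\A\to\B(H)$. In particular $\Es(\A)=\Ew(\A)=0$.
\end{theorem}

In fact the extension groups can be prescribed.

\begin{theorem}\label{thm:main2}
For every separable unital nuclear $C^*$-algebra $\D$ there exists a separable
unital simple purely infinite $C^*$-algebra $\A_\D$ with the following properties.
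\begin{enumerate}
\item $\A_\D$ does not have the LLP.
\item Every $*$-homomorphism $\A_\D\to\Q(H)$ has a completely positive
contractive lift.
\item $\Es(\A_\D)$ and $\Ew(\A_\D)$ are groups, isomorphic to $\Es(\D)$ and
$\Ew(\D)$. The K-homology exact sequences \eqref{eq:six} of $\A_\D$ and of $\D$
are isomorphic.
\end{enumerate}
\end{theorem}

Combining Theorem \ref{thm:main2} for $\D=\calO_A$ with \cite[Theorem 5.3]{Ma}, we
have the following corollary.

\begin{corollary}\label{cor:main3}
Let $A$ be an irreducible non permutation matrix with entries in $\{0,1\}$. There
is a separable unital simple $C^*$-algebra $\A$ without the LLP such that
\[
\Es(\A)\cong\K_0(\T_{A^t}),\qquad \Ew(\A)\cong\K_0(\calO_{A^t}).
\]
The K-homology exact sequence of $\A$ is isomorphic to the K-theory exact sequence
of the Toeplitz extension of $\calO_{A^t}$.
\end{corollary}

Let us describe the proof. We construct a $C^*$-algebra $\V$ with generators
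$y_1,\dots,y_n$ and a positive contraction $z$. Where $z$ is large, the $y_i$
almost satisfy the relations of $\mathrm{SL}_3(\Z)$. Where $z$ is small, further
generators certify that the $y_i$ have no almost invariant finite dimensional
subspace. The finite dimensional representations of $\mathrm{SL}_3(\Z)$ show that
$\V$ fails the LLP. On the other hand $\V$ lies in an algebra $\U$, containing a
certificate valid everywhere, all of whose unital homomorphisms into $\Q(H)$ have
completely positive lifts (Section \ref{sect:lift}). By property (T), the only
obstruction to extending a homomorphism $\V\to\Q(H)$ to $\U$ is a spectral
projection on the Hilbert--Schmidt operators. We cut this projection down to
finite rank, and conclude that the obstruction vanishes when the homomorphism
commutes with two isometries having orthogonal ranges (Section \ref{sect:iso}).
So $\V\otimes\calO_2$ is already a counterexample. Kumjian's construction
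\cite{Ku} then gives simple ones (Section \ref{sect:simple}).

The use of property (T) against lifting is due to Wassermann \cite{Wa}. The
closest earlier works known to us are Manuilov--Thomsen \cite{MT}, who measure an
extension by the ranks of Kazhdan projections, and Farah \cite{Fa}, who uses
property (T) to restrict the relative commutant of Wassermann's extension. Those
papers start from given finite dimensional representations, whereas here all
extensions have to be treated. The need for a sharp cut in Lemma \ref{lem:cut} was
suggested by Kun's expander decomposition \cite{Kun}. The certificates are
modelled on Haagerup's decomposable norm \cite{Ha}, and Lemma \ref{lem:layer} is a
form of Connes' trick \cite{Co}. The last step of Proposition \ref{prop:U} is a
standard use of quasicentral approximate units (cf.\ \cite{LS}).

\section{Preliminaries for Ext-groups and almost invariant operators}

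The symbol $\otimes$ stands for the minimal tensor product, $\odot$ for the
algebraic one, and ucp for unital completely positive. The letter $\A$ denotes a
separable unital $C^*$-algebra.

\subsection{Ext-groups and liftings}

Two extensions are weakly equivalent if they are conjugate by a unitary of
$\Q(H)$, and strongly equivalent if that unitary can be taken from $\pi(\B(H))$.
The algebra $\A$ has the \emph{LLP} if, for every ucp map from $\A$ to a quotient
of a unital $C^*$-algebra, the restriction to each finite dimensional operator
system in $\A$ has a ucp lift. If $\id_\A$ factors by ucp maps through an algebra
with the LLP, then $\A$ has the LLP.

\begin{lemma}[{\cite{Arveson}}]\label{lem:Arv}
The class of an extension is invertible in $\Es(\A)$ if and only if the extension
has a ucp lift. The ucp maps $\A\to\Q(H)$ having a ucp lift form a closed set in
the point-norm topology.
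\end{lemma}

For a unital $C^*$-algebra $C$, put $\Q_C=(\B(H)\otimes C)/(\calK(H)\otimes C)$.
We call a $*$-homomorphism $\tau:\A\to\Q(H)$ \emph{min-continuous} if
$\tau\odot\id:\A\odot C\to\Q_C$ is continuous for the minimal norm for every $C$.
This is clearly so if $\tau$ has a completely positive lift. Conversely,
Effros--Haagerup \cite{EH} proved that \eqref{eq:ext} has a ucp splitting if it
stays exact after minimal tensoring with every $C$. Applying this in the corner
determined by $\tau(1)$, we have the following lemma.

\begin{lemma}[{\cite{EH}}]\label{lem:EH}
An injective min-continuous $*$-homomorphism $\A\to\Q(H)$ has a completely
positive contractive lift. If the homomorphism is unital, it has a ucp lift.
\end{lemma}

By \cite[Chapter 5]{HR}, there is an exact sequence
\begin{equation}\label{eq:six}
0\longrightarrow\widetilde{\K}^0(\A)\longrightarrow\K^0(\A)\longrightarrow\Z
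\longrightarrow\widetilde{\K}^1(\A)\longrightarrow\K^1(\A)\longrightarrow 0,
\end{equation}
natural for unital $*$-homomorphisms. Here $\K^*(\A)=\KK^*(\A,\C)$, and
$\widetilde{\K}^1(\A)$ is the group of invertible elements of $\Es(\A)$. If
$\Es(\A)$ is a group, then $\Es(\A)=\widetilde{\K}^1(\A)$ and $\Ew(\A)=\K^1(\A)$.

\subsection{Hilbert--Schmidt operators}

Let $\HS(H)$ be the Hilbert space of Hilbert--Schmidt operators. We denote by
$L_x$ and $R_x$ the left and right multiplications by $x\in\B(H)$ on $\HS(H)$.
For contractions $y=(y_1,\dots,y_n)$ on $H$ and $X\in\HS(H)$, put
\begin{equation}\label{eq:Delta}
\Delta=1-\frac1n\sum_{i=1}^n\re(L_{y_i}R_{y_i^*}),\qquad
\Phi(X)=\frac1n\sum_{i=1}^n\|X^*y_iX\|_1 .
\end{equation}
Then $0\le\Delta\le2$ and $\Phi(X)=\Phi(|X^*|)$. Expanding the square gives
\begin{equation}\label{eq:comm}
\|vX-Xv\|_2^2\le 2n\langle\Delta X,X\rangle\qquad\text{for } v=y_i,\ y_i^* .
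\end{equation}
For a positive $\xi\in\HS(H)$, H\"older's inequality gives
$\|\xi y_i\xi\|_1\le\|\xi\|_2\|\xi^{1/2}y_i\xi^{1/2}\|_2$, so that
\begin{equation}\label{eq:Holder}
\Phi(\xi)^2\le\|\xi\|_2^2\,\langle(1-\Delta)\xi,\xi\rangle .
\end{equation}

\begin{definition}
Let $y=(y_1,\dots,y_n)$ be a tuple in a unital $C^*$-algebra. A \emph{majorant} of
$y$ is a family $(a,b)=(a_i,b_i)_{i=1}^n$ such that
$\left[\begin{smallmatrix}a_i&y_i\\ y_i^*&b_i\end{smallmatrix}\right]\ge0$ for all
$i$. Its \emph{mean} is $m(a,b)=\frac1{2n}\sum_{i=1}^n(a_i+b_i)$.
\end{definition}

\begin{lemma}\label{lem:maj}
\begin{enumerate}
\item If $(a,b)$ is a majorant of $y$, and $t_1,\dots,t_n$ are contractions
commuting with $C^*(y,a,b)$, then $\frac1n\sum_i\re(y_it_i)\le m(a,b)$.
\item If $(a,b)$ is a majorant of $y$ in $\B(H)$, then
$\Phi(X)\le\Tr(X^*m(a,b)X)$ for $X\in\HS(H)$.
\item Let $y$ be in $\B(H)$ and $t>0$. If $\Phi(\xi)\le t\|\xi\|_2^2$ for all
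positive $\xi$ of finite rank, then $y$ has a majorant in $\B(H)$ with mean at
most $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Compress the $i$th matrix by the column $(1,-t_i)$, and use
$t_i^*b_it_i\le b_i$.

(ii) A positive trace class matrix
$\left[\begin{smallmatrix}S&Z\\ Z^*&S'\end{smallmatrix}\right]$ satisfies
$2\|Z\|_1\le\Tr(S+S')$.

(iii) A majorant with mean at most $t$ has entries $a_i,b_i$ bounded by $2nt$. By
compressing and taking a weak cluster point, we may assume $\dim H<\infty$. The
self-adjoint operators dominating the mean of some majorant form a closed convex
set which is stable under adding positive operators. If $t1$ is not in this set,
there is a density matrix $\rho$ with $\inf_{(a,b)}\Tr(\rho\,m(a,b))>t$. For
$s>0$, put $\xi=(\rho+s)^{1/2}$ and
\[
a_i=\xi^{-1}|\xi y_i^*\xi|\xi^{-1},\qquad b_i=\xi^{-1}|\xi y_i\xi|\xi^{-1}.
\]
This is a majorant, and
$\Tr(\rho\,m(a,b))\le\Tr(\xi^2m(a,b))=\Phi(\xi)\le t(1+s\dim H)$. For small $s$ we
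get a contradiction.
\end{proof}

For $N\ge1$, the positive operator $E=(1-\Delta/2)^N$ on $\HS(H)$ is a convex
combination of maps $X\mapsto vXv^*$, where $v$ is a word of length at most $N$ in
the $y_i,y_i^*$.

\begin{lemma}\label{lem:layer}
Suppose that $\|X\|_2=1$ and $\langle EX,X\rangle\ge0.99$. Then the spectral
projections $p_t=1_{(t,\infty)}(X^*X)$ satisfy
$\int_0^\infty\langle Ep_t,p_t\rangle\,dt\ge 3/4$.
\end{lemma}

\begin{proof}
Write $X=u\xi$ with $\xi=|X|$. For each word $v$, the number
$\langle vXv^*,X\rangle$ is the trace of the product of
$\xi^{1/2}u^*vu\xi^{1/2}$ and $\xi^{1/2}v^*\xi^{1/2}$. The Cauchy--Schwarz
inequality therefore gives
\[
\langle EX,X\rangle^2\le\langle E|X^*|,|X^*|\rangle\langle E\xi,\xi\rangle
\le\langle E\xi,\xi\rangle ,
\]
so $\langle E\xi,\xi\rangle\ge0.98$. Write $\xi=\sum_j\alpha_jf_j$ with
$\alpha_j>0$ and mutually orthogonal rank one projections $f_j$. The matrix
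$\mu_{jk}=\Tr(E(f_j)f_k)$ is symmetric and nonnegative with row sums at most $1$.
Since $\sum\mu_{jk}\alpha_j\alpha_k\ge0.98$, we have
$\sum\mu_{jk}(\alpha_j-\alpha_k)^2\le0.04$. The integral equals
\[
\sum\mu_{jk}\min(\alpha_j,\alpha_k)^2
\ge\sum\mu_{jk}\alpha_j\alpha_k-\sum\mu_{jk}\alpha_j|\alpha_j-\alpha_k|
\ge0.98-0.2 .\qedhere
\]
\end{proof}

\subsection{Property (T)}

Put $\Gamma=\mathrm{SL}_3(\Z)$ and fix a finite presentation with generators
$g_1,\dots,g_n$. As $\Gamma$ has property (T), there is $\kappa_0\in(0,1]$ such
that in every unitary representation
\[
\Sp\Big(1-\frac1n\sum_i\re g_i\Big)\subset\{0\}\cup[\kappa_0,2]
\qquad(\text{see \cite{BHV}}).
\]
The kernel of this operator consists of the invariant vectors. Let $\W$ be the
finite set of words in $y_i,y_i^*$ consisting of $y_i^*y_i$, $y_iy_i^*$ and the
relators, with $g_i$ and $g_i^{-1}$ replaced by $y_i$ and $y_i^*$. Let $\ell$ be
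the largest length of a word in $\W$.

\begin{lemma}\label{lem:soft}
For $\delta>0$ there is $\eps_1>0$ with the following property. If
$y_1,\dots,y_n$ are contractions in a unital $C^*$-algebra and
$\|w(y)-1\|\le\eps_1$ for all $w\in\W$, then
$\Sp(1-\frac1n\sum_i\re y_i)\subset[0,\delta/2]\cup[\kappa_0/2,2]$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples in algebras $C_j$ with $\eps_1\to0$. They define a
unitary representation of $\Gamma$ in $\prod C_j/\bigoplus C_j$ for which the
above spectrum meets $[\delta/2,\kappa_0/2]$.
\end{proof}

\section{The $C^*$-algebras $\U$ and $\V$}

We fix constants in the following order. Put $\kappa=\kappa_0/6$. Choose $N$, and
then $\delta\in(0,\kappa/4)$, such that
\begin{equation}\label{eq:const}
(1-\kappa/4)^N\le\frac1{200},\qquad N\sqrt{2n\delta}\le\frac1{200}.
\end{equation}
Take $\eps_1$ from Lemma \ref{lem:soft} for this $\delta$. Choose
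$\eps\in(0,\kappa)$ with $2\sqrt{128\ell\eps}\le\eps_1$, and put
$\sigma=\eps/(16\ell)$. Note that $\kappa-\sigma>\kappa/2$.

Fix continuous functions $\chi,\chi_1:[0,1]\to[0,1]$ such that $\chi$ is $0$ on
$[0,\sigma/4]$ and $1$ on $[\sigma/2,1]$, while $\chi_1$ is $0$ on $[0,\sigma/8]$
and $1$ on $[\sigma/4,1]$. Put $\chi'=(1-\chi^2)^{1/2}$.

\begin{definition}
For $\eta\ge0$, an \emph{$\eta$-system} $(y,z,a,b)$ in a unital $C^*$-algebra
consists of contractions $y_1,\dots,y_n$, a positive contraction $z$ and a majorant
$(a,b)$ of $y$ such that
\begin{align}
\|[z,y_i]\|&\le\eta &&(i=1,\dots,n),\tag{R1}\\
(w(y)-1)^*z(w(y)-1)&\le\eps^2 &&(w\in\W),\tag{R2}\\
m(a,b)&\le1-\kappa+\kappa z .\tag{R3}
\end{align}
Two systems \emph{commute} if the $C^*$-algebras they generate commute.
\end{definition}

\begin{lemma}\label{lem:eta}
There is $\eta>0$ such that the following hold for any two commuting
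$\eta$-systems $(y,z,a,b)$ and $(\bar y,\bar z,\bar a,\bar b)$, where
$\Delta=1-\frac1n\sum_i\re(y_i\bar y_i)$ and $F=\chi_1(z)\chi_1(\bar z)$.
\begin{enumerate}
\item $\|[\chi(z),y_i]\|+\|[\chi'(z),y_i]\|\le\sigma/4$ for all $i$.
\item $\Sp(\Delta)\cap[\delta,\kappa/2]=\emptyset$.
\item If $\Delta\ge\delta$, then
$F\Delta F\ge\frac{\kappa_0}2F^2-\frac{\kappa_0}6$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a continuous function $f\ge0$ on $[0,2]$ which vanishes on $[0,\delta/2]$
and equals $\max(\kappa_0/2-t,0)$ for $t\ge\delta$.

Suppose first that $\eta=0$. By (R3) and Lemma \ref{lem:maj} (i), we have
$\Delta\ge\kappa(1-z)$ and $\Delta\ge\kappa(1-\bar z)$. In an irreducible
representation of $C^*(1,y,\bar y,z,\bar z)$, both $z$ and $\bar z$ are scalars.
If one of them is less than $\sigma/8$, then $\Delta\ge3\kappa/4$ and $F=0$ in
this representation. Otherwise (R2) bounds $\|w(y)-1\|$ and $\|w(\bar y)-1\|$ by
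$\eps\sqrt{8/\sigma}=\sqrt{128\ell\eps}$. Then Lemma \ref{lem:soft} applies to the
contractions $y_i\bar y_i$, and $\Sp(\Delta)\subset[0,\delta/2]\cup[3\kappa,2]$.
In both cases (ii) holds and $Ff(\Delta)F=0$.

A sequence of pairs of commuting $\eta_j$-systems with $\eta_j\to0$ gives a pair of
commuting $0$-systems in the product modulo null sequences. Hence, for all
sufficiently small $\eta$, we have (i), (ii) and $\|Ff(\Delta)F\|\le\kappa_0/6$.
If $\Delta\ge\delta$, then $\Delta\ge\kappa_0/2-f(\Delta)$, and (iii) follows.
\end{proof}

We fix such an $\eta$ from now on.

\begin{definition}
Let $\U$ be the universal unital $C^*$-algebra generated by an $\eta$-system
$(y,z,a,b)$ and a second majorant $(a',b')$ of $y$ satisfying
\begin{equation}
m(a',b')\le1-\kappa+\sigma .\tag{R4}
\end{equation}
Let $\V$ be the unital $C^*$-subalgebra of $\U$ generated by $y,z,a,b$.
\end{definition}

The relations bound all generators, so $\U$ exists and is separable. Although
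$(a',b')$ is omitted from the generators of $\V$, Lemma \ref{lem:maj} (i) and the
inclusion $\V\otimes C\subset\U\otimes C$ give
\begin{equation}\label{eq:min}
\frac1n\sum_{i=1}^n\re(y_i\otimes t_i)\le1-\kappa+\sigma\qquad\text{in }\V\otimes C
\end{equation}
for all contractions $t_i$ in any unital $C^*$-algebra $C$.

\section{Lifting properties of $\U$ and $\V$}\label{sect:lift}

Let $\rho_k:\Gamma\to M_{d_k}(\C)$, $k\ge1$, be pairwise inequivalent irreducible
unitary representations. They exist because $\Gamma$ is infinite and residually
finite.

\begin{proposition}\label{prop:V}
There is a unital $*$-homomorphism
$\theta:\V\to\prod M_{d_k}(\C)/\bigoplus M_{d_k}(\C)$ sending $y_i$ to the class of
$(\rho_k(g_i))_k$. Its restriction to the span of $1,y_i,y_i^*$ has no ucp lift.
Hence $\V$ does not have the LLP.
\end{proposition}

\begin{proof}
Let $C$ be the $C^*$-algebra generated by the classes $v_i$ of $(\rho_k(g_i))_k$.
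Represent $C$ faithfully and unitally on $H$. Let $\rho$ be a finite dimensional
irreducible representation of $\Gamma$. For large $k$, the representation
$\rho_k\otimes\bar\rho$ has no nonzero invariant vector. So
$1-\frac1n\sum_i\re(v_i\otimes\bar\rho(g_i))\ge\kappa_0$, and $\rho$ is not
contained in the representation $g_i\mapsto v_i$. Thus no nonzero
Hilbert--Schmidt operator commutes with the $v_i$, and the operator $\Delta$ of
\eqref{eq:Delta} for the tuple $v$ is at least $\kappa_0$.

By \eqref{eq:Holder} and Lemma \ref{lem:maj} (iii), $v$ has a majorant $(a',b')$ in
$\B(H)$ with mean at most $(1-\kappa_0)^{1/2}\le1-\kappa$. Together with $y=v$ and
$z=a_i=b_i=1$, it satisfies all relations of $\U$. The resulting representation of
$\U$ maps $\V$ onto $C$, which gives $\theta$.

A ucp lift would give ucp maps $\varphi_k$ with
$\|\varphi_k(y_i)-\rho_k(g_i)\|\to0$. By \eqref{eq:min},
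\[
\frac1n\sum_i\re(\varphi_k(y_i)\otimes\bar\rho_k(g_i))\le1-\kappa+\sigma<1 .
\]
This is impossible for large $k$, since $\rho_k\otimes\bar\rho_k$ has an invariant
unit vector.
\end{proof}

\begin{proposition}\label{prop:U}
Every unital $*$-homomorphism $\U\to\Q(H)$ has a ucp lift.
\end{proposition}

\begin{proof}
Such a homomorphism is a solution $x=(y,z,a,b,a',b')$ in $\Q(H)$ of the relations
of $\U$. Call a solution \emph{strict} if every defining inequality, including the
norm and positivity conditions, holds with a positive margin. By Lemma
\ref{lem:Arv}, it suffices to approximate $x$ by images of solutions in $\B(H)$.

We first join a solution close to $x$ to a scalar solution by a path of strict
solutions. For $\lambda\in(0,1]$, put $s=1-4\lambda\sigma$ and
\begin{gather*}
y_\lambda=sy,\qquad z_\lambda=(1-\lambda)z,\qquad (a'_\lambda,b'_\lambda)=s(a',b'),\\
(a_\lambda,b_\lambda)=s\big((1-\lambda)(a,b)+\lambda(a',b')\big).
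\end{gather*}
Both families are majorants of $y_\lambda$. Since $\kappa\le1/2$, we have
\begin{align*}
m(a_\lambda,b_\lambda)&\le s(1-\kappa+\kappa z_\lambda+\lambda\sigma)
\le1-\kappa+\kappa z_\lambda-\lambda\sigma,\\
m(a'_\lambda,b'_\lambda)&\le1-\kappa+\sigma-2\lambda\sigma .
\end{align*}
For $w\in\W$ we have $\|w(y_\lambda)-w(y)\|\le4\ell\lambda\sigma=\lambda\eps/4$.
Hence
\[
\|z_\lambda^{1/2}(w(y_\lambda)-1)\|\le(1-\lambda)^{1/2}(1+\lambda/4)\eps
\le(1-\lambda/4)\eps .
\]
The conditions $\|y_i\|\le1$, $z\le1$ and (R1) also become strict.

Fix a small $\lambda_0>0$ and let $\lambda$ run from $\lambda_0$ to $1$. At the end
$z_1=0$, and we continue the path by multiplying all generators by a scalar
decreasing from $1$ to $0$. Along this compact path all conditions hold with a
uniform margin, except the positivity of $z$ and of the $2\times2$ matrices. Add a
small positive scalar to $z$ and to all entries $a_i,b_i,a_i',b_i'$. We obtain a
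path $x(t)$, $0\le t\le1$, of strict solutions such that $x(1)$ is scalar and
$x(0)$ is as close to $x$ as we wish.

Lift this to a continuous path $\tilde x(t)$ in $\B(H)$ with $\tilde x(1)$ scalar,
lifting self-adjoint generators to self-adjoint ones. Let $C$ be the separable
unital $C^*$-algebra generated by the path and $\calK(H)$. Let $(u_k)$ be an
approximate unit of $\calK(H)$ which is quasicentral for $C$. Then
$f\otimes c\mapsto(f(u_k)c)_k$ defines a unital $*$-homomorphism
\[
\Theta:C([0,1],C)\longrightarrow\ell^\infty(\B(H))/c_0(\B(H)),
\]
which vanishes on $C_0([0,1),\calK(H))$. Modulo this ideal, $\tilde x$ is a strict
solution. So $\Theta(\tilde x)$ is a strict solution. If $(x_k)$ represents it,
with self-adjoint entries where required, then $x_k$ is a solution in $\B(H)$ for
large $k$. Finally $\pi(f(u_k)c)=f(0)\pi(c)$, so $\pi(x_k)\to x(0)$.
\end{proof}

\section{Extensions commuting with two isometries}\label{sect:iso}

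Throughout this section, $\tau:\V\to\Q(H)$ is a unital $*$-homomorphism such that
$\tau(\V)'\cap\Q(H)$ contains two isometries with orthogonal ranges. We will show
that $\tau$ extends to $\U$.

Let $s_1,s_2\in\B(H)$ be lifts of the isometries. We use the letters $y_i$ and $z$
also for lifts of $\tau(y_i)$ and $\tau(z)$, chosen to be contractions with
$z\ge0$. Define $\Delta$ and $\Phi$ by \eqref{eq:Delta}, and put
$E=(1-\Delta/2)^N$. Fix projections $e_1\ge e_2\ge\cdots$ which tend strongly to
$0$, with each $1-e_m$ of finite rank.

Let $\M$ be the $C^*$-algebra on $\HS(H)$ generated by all $L_x$ and $R_x$. Under
$\HS(H)=H\otimes\bar H$ it is $\B(H)\otimes\B(\bar H)$. Let $\J$ be the ideal of
$\M$ generated by $L_k,R_k$ for $k\in\calK(H)$. It contains the compact operators
on $\HS(H)$. The maps $x\mapsto L_x$ and $x\mapsto R_{x^*}$ induce a linear and a
conjugate linear $*$-homomorphism from $\Q(H)$ to $\M/\J$ with commuting ranges.
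They produce two commuting $\eta$-systems, to which Lemma \ref{lem:eta} applies.
The element called $\Delta$ in that lemma is $\Delta+\J$.

Let $P$ be the spectral projection of $\Delta$ for $[0,\delta]$.

\begin{lemma}\label{lem:P}
The essential spectrum of $\Delta$ does not meet $[\delta,\kappa/2]$. In
particular $P$ is a continuous function of $\Delta$, and $(1-P)E$ has essential
norm at most $1/200$. The operators $[P,L_{s_i}]$, and $PJ$ for $J\in\J$, are
compact.
\end{lemma}

\begin{proof}
Let $f$ be a real continuous function supported in $[0,\kappa-\sigma)$. By
\eqref{eq:min}, the image of $f(\Delta)$ in $\Q(H)\otimes\B(\bar H)$ is zero. For a
finite rank projection $k$, the operator $R_kf(\Delta)^2R_k$ thus lies in
$\B(H)\otimes M_d(\C)$ for some $d$, and vanishes in $\Q(H)\otimes M_d(\C)$. Hence
$f(\Delta)R_k$ is compact. Since $\Delta$ commutes with $X\mapsto X^*$, the
operator $f(\Delta)L_k$ is compact as well. Therefore $f(\Delta)J$ is compact for
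all $J\in\J$.

By Lemma \ref{lem:eta} (ii), we may choose such an $f$ equal to $1$ on
$[\delta,\kappa/2]$ with $f(\Delta)\in\J$. Then $f(\Delta)^2$ is compact, which
proves the first assertion. The bound for $(1-P)E$ follows from \eqref{eq:const}.
Now $P$ is itself of the form $f(\Delta)$, so $PJ$ is compact for $J\in\J$. As
$[\Delta,L_{s_i}]\in\J$, we have $[P,L_{s_i}]\in\J$. Hence
$[P,L_{s_i}]=P[P,L_{s_i}]+[P,L_{s_i}]P$ is compact.
\end{proof}

We want to cut $P$ down to a finite rank projection which still almost commutes
with the $L_{s_i}$. Right multiplications commute with $L_{s_i}$, but the
compression to $P$ of a slowly varying cutoff need not have a spectral gap. The
next lemma corrects the cutoff so that it does. Put $\Lambda=1000$.

\begin{lemma}\label{lem:cut}
Suppose that $P$ has infinite rank. There are self-adjoint $h_m\in\B(H)$ with the
following properties.
\begin{enumerate}
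\item The operators $h_m+\Lambda$ have finite rank, are uniformly bounded and tend
strongly to $0$.
\item For each $m$ there is $X=PX$ with $\langle Xh_m,X\rangle>0$.
\item For large $m$, we have $\|P(Xh_m)\|_2\ge\|X\|_2/40$ whenever $X=PX$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a quasicentral approximate unit $(u_m)$ for $y_1,\dots,y_n$, with $u_m$ a
convex combination of the $1-e_j$, $j\ge m$ (\cite{Arveson}). Since $PR_{u_m}$ is
compact and $P$ has infinite rank, there is a unit vector $X_m=PX_m$ with
$\|X_mu_m\|_2<1/4$. Choose $m'>m$ with $\|X_m-X_mu_{m'}\|_2<1/4$, and put
$q_m=u_{m'}-u_m$. This is a self-adjoint contraction of finite rank with
\[
q_m=e_mq_me_m,\qquad\langle X_mq_m,X_m\rangle>1/2,\qquad\|[q_m,y_i]\|\to0 .
\]
For operators $r$ of finite rank with $0\le r\le e_m$, define
\[
G(r)=\langle Er,r\rangle+\Lambda\Tr\big(r(2q_m-1)\big).
\]
Since $\langle Er,r\rangle\le\Tr(r)$, we have $G\le2\Lambda\|q_m\|_1$. Choose $r_m$
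with $G(r_m)\ge\sup G-1/16$, and put
\[
h_m=2E(r_m)+\Lambda(2q_m-1).
\]
Then (i) holds because $r_m$ and $q_m$ are contractions supported under $e_m$.
Property (ii) holds for $X_m$ because $E(r_m)\ge0$. We prove (iii) in three steps,
dropping the index $m$.

\emph{Step 1. If $X=Xe$ and $\langle EX,X\rangle\ge0.99\|X\|_2^2$, then
$\|Xhe\|_2\ge\|X\|_2/16$.}

Let $p\le e$ be a finite rank projection. Put
\[
x_0=-pr-(1-p)rp,\qquad x_1=p(1-r)-(1-p)rp .
\]
Then $r+x_0=(1-p)r(1-p)$ and $r+x_1=(1-p)r(1-p)+p$ both lie between $0$ and $e$.
The choice of $r$ gives
\[
\Tr(hx_j)+\langle Ex_j,x_j\rangle=G(r+x_j)-G(r)\le1/16 .
\]
As $x_j=ex_je$, the formulas for $x_j$ show that
$|\Tr(hx_j)|\le2\|phe\|_2\|p\|_2$. Since $p=x_1-x_0$ and $E\ge0$, we obtain
\begin{equation}\label{eq:p}
\langle Ep,p\rangle\le2\langle Ex_0,x_0\rangle+2\langle Ex_1,x_1\rangle
\le8\|phe\|_2\|p\|_2+\tfrac14\|p\|_2^2 .
\end{equation}
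Here we used $\|p\|_2\ge1$ for $p\ne0$; for $p=0$ the inequality is trivial.

Assume $\|X\|_2=1$. Apply \eqref{eq:p} to the projections $p_t$ of Lemma
\ref{lem:layer} and integrate. Since $\int p_t\,dt=X^*X$, the Cauchy--Schwarz
inequality gives $3/4\le8\|Xhe\|_2+1/4$.

\emph{Step 2. If $X=PX$ and $\|X\|_2=1$, then $\|Xh\|_2\ge1/20$.}

Suppose not, and put $X'=Xe$, $X''=X(1-e)$. As $q(1-e)=0$, we have
\[
Xh(1-e)=2XE(r)(1-e)-\Lambda X'',\qquad X''he=2X''E(r)e .
\]
The first identity gives $\|X''\|_2\le1/400$, and then the second gives
$\|X''he\|_2\le1/200$. By \eqref{eq:const},
\[
\langle EX',X'\rangle\ge(1-\delta/2)^N-2\|X''\|_2\ge0.99 .
\]
Step 1 applies to $X'$, and
$\|Xh\|_2\ge\|Xhe\|_2\ge0.99/16-1/200>1/20$. This is a contradiction.

\emph{Step 3. We have $\limsup_m\|(1-P)R_{h_m}P\|\le1/50$.}

Let $X=PX$ be a unit vector. By \eqref{eq:comm} and \eqref{eq:const}, we have
$\|vX-Xv\|_2\le1/200$ for every word $v$ occurring in $E$. Hence
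\[
\|X\,E(r_m)-E(Xr_m)\|_2\le1/200 .
\]
The self-adjoint contractions $R_{r_m}$ tend strongly to $0$. So Lemma \ref{lem:P}
gives $\limsup_m\|(1-P)ER_{r_m}\|\le1/200$. Therefore
$\limsup_m\|(1-P)R_{E(r_m)}P\|\le1/100$. Finally $\|[R_{q_m},P]\|\to0$, because $P$
is a continuous function of $\Delta$. This proves Step 3.

Steps 2 and 3 imply (iii), since $1/20-1/50>1/40$.
\end{proof}

\begin{lemma}\label{lem:finite}
The projection $P$ has finite rank. Consequently $\Delta+\J\ge\kappa/2$ in $\M/\J$.
\end{lemma}

\begin{proof}
Suppose that $P$ has infinite rank, and take $h_m$ as in Lemma \ref{lem:cut}. On
the range of $P$, consider
\[
K_m=PR_{h_m+\Lambda}P,\qquad V_i=PL_{s_i}P .
\]
By Lemma \ref{lem:P}, the $K_m$ are compact, and $V_i^*V_j$ is equal modulo compact
operators to $P$ for $i=j$ and to $0$ for $i\ne j$. The self-adjoint operators
$R_{h_m+\Lambda}$ are uniformly bounded, tend strongly to $0$ and commute with
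$L_{s_i}$. Since $[P,L_{s_i}]$ is compact, it follows that $\|[K_m,V_i]\|\to0$.

For large $m$, the spectrum of $K_m$ meets $(\Lambda,\infty)$ and misses
$(\Lambda-1/40,\Lambda+1/40)$. So the spectral projection $\Pi_m$ of $K_m$ for
$(\Lambda,\infty)$ is nonzero and of finite rank. It equals $f(K_m)$ for a
continuous function $f$ independent of $m$, so $\|[\Pi_m,V_i]\|\to0$. Moreover
$\Pi_m\le\Lambda^{-2}K_m^2$ tends strongly to $0$. Hence the operators
$U_i=\Pi_mV_i\Pi_m$ satisfy
\[
\|U_i^*U_i-\Pi_m\|\to0,\qquad\|U_1^*U_2\|\to0 .
\]
For large $m$, the row $(U_1,U_2)$ is then an injective map from two copies of the
range of $\Pi_m$ into one copy. This is absurd.

Thus $P\in\J$, and the last assertion follows from Lemma \ref{lem:eta} (ii).
\end{proof}

We now reach the following proposition.

\begin{proposition}\label{prop:extend}
Let $\tau:\V\to\Q(H)$ be a unital $*$-homomorphism whose range commutes with two
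isometries having orthogonal ranges. Then $\tau$ extends to a unital
$*$-homomorphism $\U\to\Q(H)$. In particular $\tau$ has a ucp lift.
\end{proposition}

\begin{proof}
We claim that for some $m$,
\begin{equation}\label{eq:claim}
\Phi(\xi)\le(1-\kappa+\sigma)\|\xi\|_2^2
\quad\text{for all positive }\xi=e_m\xi e_m\text{ of finite rank.}
\end{equation}
Given this, Lemma \ref{lem:maj} (iii) provides a majorant of $(e_my_ie_m)_i$ with
mean at most $1-\kappa+\sigma$. Its image in $\Q(H)$ is a majorant of
$(\tau(y_i))_i$ satisfying (R4). So $\tau$ extends to $\U$, and Proposition
\ref{prop:U} applies.

Suppose that \eqref{eq:claim} fails for every $m$, and take counterexamples $\xi_m$
with $\|\xi_m\|_2=1$. Note that $\|k\xi_m\|_2\to0$ for every compact $k$. Put
$c=\chi(z)$ and $d=\chi'(z)$, so that $c^2+d^2=1$. By Lemma \ref{lem:eta} (i), the
operator
\[
y_i-cy_ic-dy_id=c[c,y_i]+d[d,y_i]
\]
has essential norm at most $\sigma/4$. Hence
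\begin{equation}\label{eq:split}
\Phi(\xi_m)\le\Phi(c\xi_m)+\Phi(d\xi_m)+\sigma/4+o(1).
\end{equation}

The image under $\tau$ of the majorant $(a,b)$ lifts to a majorant of a compact
perturbation of $y$. Since $dzd\le\frac\sigma2d^2$, relation (R3) and Lemma
\ref{lem:maj} (ii) give
\begin{equation}\label{eq:d}
\Phi(d\xi_m)\le(1-\kappa+\sigma/2)\|d\xi_m\|_2^2+o(1).
\end{equation}

Next put $\zeta_m=(c\xi_m^2c)^{1/2}$. Then $\Phi(c\xi_m)=\Phi(\zeta_m)$ and
$\|c\xi_m\|_2=\|\zeta_m\|_2$. For compact $k$ we have
$\|k\zeta_m\|_2=\|kc\xi_m\|_2\to0$. As $\zeta_m$ is self-adjoint,
$\|J\zeta_m\|_2\to0$ for every $J\in\J$. Moreover
$\chi_1(z)\zeta_m\chi_1(z)=\zeta_m$, because $\chi_1\chi=\chi$. By Lemma
\ref{lem:finite}, we may apply Lemma \ref{lem:eta} (iii) in $\M/\J$, and we get
\[
\langle\Delta\zeta_m,\zeta_m\rangle\ge\frac{\kappa_0}3\|\zeta_m\|_2^2-o(1).
\]
Since $(1-\kappa_0/3)^{1/2}\le1-\kappa$, inequality \eqref{eq:Holder} yields
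\begin{equation}\label{eq:c}
\Phi(c\xi_m)\le(1-\kappa)\|c\xi_m\|_2^2+o(1).
\end{equation}
By \eqref{eq:split}, \eqref{eq:d} and \eqref{eq:c}, we have
$\limsup_m\Phi(\xi_m)\le1-\kappa+3\sigma/4$. This contradicts the choice of $\xi_m$.
\end{proof}

\section{Simple $C^*$-algebras and their extension groups}\label{sect:simple}

\begin{lemma}\label{lem:O2}
Every $*$-homomorphism $\tau:\V\otimes\calO_2\to\Q(H)$ is min-continuous.
\end{lemma}

\begin{proof}
We may assume $\tau\ne0$. The corner $\tau(1)\Q(H)\tau(1)$ is the Calkin algebra of
a subspace of $H$. By Proposition \ref{prop:extend}, the restriction of $\tau$ to
$\V$ has a completely positive lift. For a unital $C^*$-algebra $C$, it therefore
induces a $*$-homomorphism $\V\otimes C\to\Q_C$. Its range commutes with
$\tau(1\otimes\calO_2)\otimes1$. Since $\calO_2$ is nuclear, we obtain a
$*$-homomorphism $\V\otimes C\otimes\calO_2\to\Q_C$, which extends $\tau\odot\id$.
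\end{proof}

Let $\A_1$ be a separable unital $C^*$-algebra, represented faithfully and unitally
on $H$ with $\A_1\cap\calK(H)=0$. Consider the Hilbert $\A_1$-module
$\X=H\otimes\A_1$, with $\A_1$ acting from the left on the factor $H$. Let $\T_\X$
be its Toeplitz--Pimsner algebra, generated on the Fock module by $\A_1$ and the
creation operators $T_\xi$, $\xi\in\X$. It is separable and unital, and compression
to the vacuum is a conditional expectation onto $\A_1$. We use the following facts.
Pimsner \cite[Theorems 3.4 and 4.4]{Pi} proved that Toeplitz--Pimsner algebras are
universal for Toeplitz representations, and that $\A_1\subset\T_\X$ is a
KK-equivalence. Kumjian \cite{Ku} proved that, for this $\X$, the algebra $\T_\X$
equals the Cuntz--Pimsner algebra and is simple and purely infinite.

\begin{lemma}\label{lem:Toep}
A $*$-homomorphism $\tau:\T_\X\to\Q(H)$ is min-continuous if its restriction to
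$\A_1$ is min-continuous.
\end{lemma}

\begin{proof}
Let $C$ be a unital $C^*$-algebra and $\psi=\tau\odot\id:\T_\X\odot C\to\Q_C$. By
assumption, $\psi$ gives a $*$-homomorphism $\psi_0:\A_1\otimes C\to\Q_C$. The map
$t(\xi\otimes c)=\psi(T_\xi\otimes c)$ satisfies
$t(\zeta)^*t(\zeta')=\psi_0(\langle\zeta,\zeta'\rangle)$ on $\X\odot C$. So $t$ is
contractive, and $(\psi_0,t)$ extends to a Toeplitz representation of the exterior
tensor product $\X\otimes C$ over $\A_1\otimes C$. The Fock module of $\X\otimes C$
is the tensor product of the Fock module of $\X$ with $C$. Hence
$\T_{\X\otimes C}=\T_\X\otimes C$, and the universal property gives the required
extension of $\psi$.
\end{proof}

\medskip
\noindent\emph{Proof of Theorem \ref{thm:main2}.}
Put $\A_1=(\V\otimes\calO_2)\oplus\D$, and let $\A_\D=\T_\X$ be the algebra
constructed above from $\A_1$.

(i) Fix a state $\omega$ of $\V$. The map $v\mapsto(v\otimes1,\omega(v)1)$ is a ucp
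map $\V\to\A_1\subset\A_\D$. It has a ucp left inverse, composed of the conditional
expectation onto $\A_1$, the projection onto $\V\otimes\calO_2$ and a slice map. By
Proposition \ref{prop:V}, $\A_\D$ does not have the LLP.

(ii) Let $\tau:\A_\D\to\Q(H)$ be a nonzero $*$-homomorphism. It is min-continuous
on $\V\otimes\calO_2$ by Lemma \ref{lem:O2}, and on $\D$ by nuclearity. Hence it is
min-continuous on $\A_1$, and on $\A_\D$ by Lemma \ref{lem:Toep}. As $\A_\D$ is
simple, $\tau$ is injective, and Lemma \ref{lem:EH} gives the lift. The lift can be
taken ucp if $\tau$ is unital.

(iii) By Lemma \ref{lem:Arv}, $\Es(\A_\D)$ and its quotient $\Ew(\A_\D)$ are
groups. Since $\calO_2$ is KK-equivalent to $0$, so is $\V\otimes\calO_2$. Thus the
unital $*$-homomorphisms
\[
\D\longleftarrow\A_1\longrightarrow\A_\D
\]
are both KK-equivalences. By the five lemma, they induce isomorphisms of the exact
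sequences \eqref{eq:six}. \qed

\medskip
\noindent\emph{Proof of Theorem \ref{thm:main1}.}
Take $\A=\A_\C$. By Theorem \ref{thm:main2}, $\A$ fails the LLP and
$\Es(\A)\cong\Es(\C)=0$. A unital $*$-homomorphism $\tau:\A\to\Q(H)$ is injective,
so it is strongly equivalent to $\pi\circ\rho$ for a unital representation $\rho$.
A unitary conjugate of $\rho$ lifts $\tau$. \qed

\section{Examples}

{\bf 1.} For the Cuntz algebra $\D=\calO_k$ with $2\le k<\infty$, the algebra
$\A_\D$ fails the LLP and has $\Es(\A_\D)\cong\Z$ and
$\Ew(\A_\D)\cong\Z/(k-1)\Z$. For $\D=C(S^1)$, both groups are $\Z$.

\medskip
\noindent{\bf 2.} The semigroup $\Es(\V\otimes\calO_2)$ is a group, by Lemmas
\ref{lem:O2}, \ref{lem:EH} and \ref{lem:Arv}. The semigroup $\Es(\V)$ is not.
Indeed, regard the map $\theta$ of Proposition \ref{prop:V} as a block diagonal
homomorphism into $\Q(\bigoplus_k\C^{d_k})$, and add a trivial extension to it. A
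ucp lift of the sum, compressed to the blocks, would contradict that proposition.
So, unlike the LLP, invertibility of all extensions does not pass to the range of a
conditional expectation.

\medskip
\noindent{\bf 3.} Let $\A$ be as in Theorem \ref{thm:main1}. All unital essential
extensions of $\A$ split, whereas by Kirchberg's theorem \cite{Ki} the cone
$C_0((0,1],\A)$ has a non-invertible extension. Thus the cone cannot be removed
from Kirchberg's characterization of the LLP.

\medskip
Our counterexamples all contain a unital or nonunital copy of $\calO_2$, and the
proof uses this. We do not decide whether a full group $C^*$-algebra can be a
counterexample.

\end{document}
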